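\documentclass[11pt,leqno]{article}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\hocolim}{\operatorname{hocolim}}
\newcommand{\bpi}{\boldsymbol{\pi}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cplx}{{\mathbb C}}
\newcommand{\aff}{{\mathbb A}}
\newcommand{\aone}{{\mathbb A}^1}
\newcommand{\gm}{{{\mathbb G}_{m}}}
\newcommand{\ho}[1]{{\mathcal H}({#1})}
\newcommand{\hob}[1]{{\mathcal H}^{b}({#1})}
\newcommand{\Sm}{{\mathcal Sm}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\an}{{\mathrm{an}}}
\newcommand{\M}{{\mathbf M}}
\newcommand{\R}{{\mathbf R}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}

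\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{remintro}[thmintro]{Remark}
\newtheorem{ex}[thm]{Example}

\numberwithin{equation}{section}

\begin{document}

\title{{\bf Higher $R$-equivalence and Berkovich spaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a non-archimedean topological realization of the birational $\aone$-homotopy category. Using it, we show that every finite complex is a retract of the space of higher $R$-equivalence classes of a smooth projective variety with universally trivial Chow group of $0$-cycles.
\end{abstract}

\section{Introduction}
Let $X$ be a smooth proper variety over a field $k$. Asok and Haesemeyer \cite{AH} showed that the $S^1$-stable homotopy sheaf $\bpi_0^s(X_+)$ knows whether $X$ has a rational point. They did so by mapping it to the free abelian sheaf on $R$-equivalence classes, and over perfect fields their map is now known to be an isomorphism \cite{Koizumi}. Once $\gm$ is inverted, points are replaced by $0$-cycles. All of this takes place in degree $0$. The aim of this note is to show that in higher degrees the gap between the birational theory of points and that of $0$-cycles contains every finite homotopy type.

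For a field $F$, write $\ho{F}$ for the Morel--Voevodsky $\infty$-category of motivic spaces \cite{MV}, and $\hob{F}$ for its localization at dense open immersions (see \cite{Pelaez, Maity}). For an extension $F/k$, set
\[
\M_F(X) := \Map_{\ho{F}}(\Spec F, X_F), \qquad \R_F(X) := \Map_{\hob{F}}(\Spec F, X_F).
\]
The homotopy groups of $\M_F(X)$ are the groups $\bpi_i^{\aone}(X_F)(F)$. The homotopy type $\R_F(X)$ is a stable birational invariant of $X$, and its set of components is Manin's set $X(F)/R$ \cite{AM, KS, Maity}. We think of its homotopy groups as higher $R$-equivalence groups. If $X$ is retract rational, then $\R_F(X)$ is contractible.

\begin{thmintro}
\label{thmintro:main}
Let $P$ be a non-empty finite simplicial complex. In each of the following two settings there is a smooth projective geometrically connected $k$-variety $X$, with the stated property, together with maps
\[
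|P| \longrightarrow \M_F(X) \longrightarrow \R_F(X) \longrightarrow |P|
\]
whose composite is homotopic to the identity.
\begin{itemize}
\item[i)] The field $k$ is any subfield of a $p$-adic field (e.g., $\Q$ or $\Q_p$), and $F = k$. The variety $X$ becomes rational over a quadratic extension of $k$, and also over a cubic extension.
\item[ii)] The field $k$ is $\cplx$, and $F$ is the function field of a fixed abelian surface. The variety $X$ has unirational parametrizations of degrees $2$ and $3$.
\end{itemize}
In both settings $X$ is universally $CH_0$-trivial.
\end{thmintro}

The birational Chow motive of $X$ is thus that of a point, while its higher $R$-equivalence groups contain the homotopy groups of $P$ as retracts. For rationally connected varieties over a $p$-adic field, Koll\'ar \cite{KollarLocal} proved that $\pi_0\R_k(X)$ is finite. By Theorem \ref{thmintro:main}, every finitely presented group is a retract of $\pi_1 \R_k(X)$ for some such variety. The theorem also yields universally $CH_0$-trivial $n$-folds over $\Q$ that are not stably birational to any variety of dimension less than $n-5$ (Example \ref{ex:sphere}). The $S^1$-stable statement is given in Remark \ref{rem:stable}.

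The first map in Theorem \ref{thmintro:main} comes from a configuration of affine spaces in $X$. The work lies in constructing the last one, and for this we introduce a new invariant. If $F$ has a non-archimedean absolute value, we single out a subspace $\G(V)$ of the Berkovich space of an $F$-variety $V$, called its {\em Gauss locus} (Definition \ref{defn:gauss}). It contains the rational points, and it plays the part of the real locus of a real variety. Unlike the real locus, it does not change its weak homotopy type when a subvariety is removed or blown up.

\begin{thmintro}
\label{thmintro:realization}
Let $F$ be a field with a non-trivial non-archimedean absolute value, of any characteristic and residue characteristic. The functor $V \mapsto \G(V)$ extends to a colimit-preserving functor from $\hob{F}$ to spaces, which sends $\Spec F$ to a point. In particular, the weak homotopy type of $\G(V)$ is a stable birational invariant of smooth $F$-varieties.
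\end{thmintro}

\begin{remintro}
The closest earlier results concern degree $0$. Parimala \cite{Parimala} found projective homogeneous varieties with a $0$-cycle of degree $1$ and no rational point. Fiammengo and L\"uders \cite{FL} recently found rationally connected complex varieties that are universally $CH_0$-trivial but not universally $R$-trivial. Their existence theorem corresponds to the case of Theorem \ref{thmintro:main}(ii) where $P$ consists of two points. Additive stable birational invariants of degenerations were introduced in \cite{NS, HS}, and a Berkovich realization of motives in \cite{Vezzani}.

The proof borrows three ideas. The homotopies that thicken a point into a polydisc are due to Berkovich \cite{Berkovich}; compare the inflation homotopy of \cite{HL}. The use of rational functions that are bounded on rational points goes back to Kochen \cite{Kochen}. Confining points near an elliptic curve by means of an anisotropic form is a device of Koll\'ar \cite{KollarZero}.

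We do not compute $\R_F(X)$ itself, only a retract of it. Nor do we settle the question of Asok and Morel \cite{AM} whether $\aone$-connected smooth proper varieties are retract rational. By Corollary \ref{cor:obstruction}, the Gauss locus cannot separate these two properties.
\end{remintro}

\section{Proof of Theorem \ref{thmintro:main}}
We begin by fixing notation. Let $F$ be a field with a non-trivial non-archimedean absolute value, and let $K$ be its completion. The residue field of a valued field $H$ is denoted $\widetilde{H}$. Write $\Sm_F$ for the category of smooth separated $F$-schemes of finite type.

For $V \in \Sm_F$, let $V^{\an}$ be the Berkovich space of $V_K$. If $V$ is affine, this is the set of multiplicative seminorms on ${\mathcal O}(V_K)$ that extend the absolute value of $K$, with the topology of pointwise convergence. The completed residue field of $\xi \in V^{\an}$ is denoted $H(\xi)$.

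\subsubsection*{The Gauss locus}
Let $H$ be a complete valued field and let $r = (r_1,\ldots,r_n)$ be a tuple of positive real numbers, with $n \geq 0$. Write $H_r$ for the completion of $H(T_1,\ldots,T_n)$ with respect to the Gauss norm
\[
\Big|\sum a_{\nu}T^{\nu}\Big| = \max_{\nu} |a_{\nu}|r^{\nu}.
\]
We have $(H_r)_s = H_{(r,s)}$. For $n = 1$, the residue field of $H_r$ is $\widetilde{H}$ if no positive power of $r$ lies in $|H^{\times}|$, and is a rational function field in one variable over $\widetilde{H}$ otherwise. Hence the residue field of $H_r$ is purely transcendental over $\widetilde{H}$ for every $n$.

\begin{defn}
\label{defn:gauss}
The {\em Gauss locus} of $V \in \Sm_F$ is the subspace $\G(V) \subset V^{\an}$ of those $\xi$ for which $H(\xi)$ admits an isometric $K$-embedding into $K_r$ for some tuple $r$.
\end{defn}

This defines a functor from $\Sm_F$ to topological spaces. It preserves disjoint unions, takes open covers to open covers, and sends $\Spec F$ to a point. If $\xi \in \G(V)$, then every field $H(\xi)_s$ again embeds into some $K_r$. Consequently, a point with values in $H(\xi)_s$ of any $W \in \Sm_F$ defines an element of $\G(W)$.

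\subsection{Birational invariance of the Gauss locus}

\begin{lem}
\label{lem:aone}
For $V \in \Sm_F$, the projection $q: \G(V \times \aone) \to \G(V)$ is a homotopy equivalence.
\end{lem}

\begin{proof}
The homotopy we construct is compatible with open immersions, so we may assume $V$ is affine. Let $t$ be the coordinate on $\aone$. For $\xi \in \G(V)$ and $r \geq 0$, let $\gamma_r(\xi)$ be the seminorm $\sum a_it^i \mapsto \max |a_i(\xi)|r^i$. For $\eta \in \G(V \times \aone)$ and $r \geq 0$, let $\eta_r$ be the seminorm
\[
a \longmapsto \max_i |b_i(\eta)|r^i, \qquad \text{where } a(t+T) = \sum b_iT^i \text{ with } b_i \in {\mathcal O}(V_K)[t].
\]
Both seminorms lie in $\G(V \times \aone)$, and both depend continuously on the point and on $r$. We have $\eta_0 = \eta$, and $\gamma_0$ is the zero section.

The Gauss norm of radius $r$ is invariant under translation by an element of absolute value at most $r$. Hence $\eta_r = \gamma_r(q(\eta))$ for $r = |t(\eta)|$. Follow $\eta_r$ as $r$ increases from $0$ to $|t(\eta)|$, and then follow $\gamma_r(q(\eta))$ as $r$ decreases to $0$. This is a homotopy from the identity to $\gamma_0 \circ q$.
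\end{proof}

\begin{prop}
\label{prop:birational}
If $U \to V$ is a dense open immersion in $\Sm_F$, then $\G(U) \to \G(V)$ is a weak homotopy equivalence.
\end{prop}

\begin{proof}
A continuous map is a weak equivalence if it is one over each member of an open cover of the target that is closed under finite intersections \cite[Theorem 6]{McCord}. We may therefore assume that $V$ is affine and \'etale over $\aff^n$. Then
\[
{\mathcal O}(V_K) = K[t_1,\ldots,t_n,w_1,\ldots,w_l]/(g_1,\ldots,g_l),
\]
with $\det(\partial g_i/\partial w_j)$ invertible. Let $f: (D^i,\partial D^i) \to (\G(V),\G(U))$ be a map of pairs, where $D^i$ is a closed ball of dimension $i \geq 0$. It is enough to deform $f$, through maps of pairs, to a map with image in $\G(U)$.

Let $C$ be the image of $f$, which is compact. Let $A$ be the completion of ${\mathcal O}(V_K)$ for the supremum seminorm on $C$. For $\epsilon > 0$, let $A_{\epsilon}$ be the Banach algebra of series $\sum a_{\nu}T^{\nu}$ in $T_1,\ldots,T_n$ over $A$ with $\|a_{\nu}\|\epsilon^{|\nu|} \to 0$.

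After multiplication by the inverse of the Jacobian matrix, the system $g(t+T,w+w') = 0$ takes the form $w' = G(T,w')$. Here $G$ is a tuple of polynomials over ${\mathcal O}(V_K)$, and each of its monomials either involves $T$ or has degree at least $2$ in $w'$. For small $\epsilon$, the map $w' \mapsto G(T,w')$ is therefore a contraction of the ball of radius $\sqrt{\epsilon}$ in $A_{\epsilon}^l$. Its fixed point has no constant term. We obtain a $K$-algebra homomorphism
\[
{\mathcal O}(V_K) \longrightarrow A_{\epsilon}, \qquad a \longmapsto \sum a_{\nu}T^{\nu},
\]
such that $a_0 = a$ and $t_j \mapsto t_j + T_j$.

For $\xi \in C$ and $0 \leq r \leq \epsilon$, let $h(\xi,r)$ be the seminorm $a \mapsto \max_{\nu}|a_{\nu}(\xi)|r^{|\nu|}$. For fixed $a$, this expression is a uniform limit of continuous functions of $(\xi,r)$, so $h$ is continuous. We have $h(\xi,0) = \xi$.

For $r > 0$, the seminorm $h(\xi,r)$ is induced by a point of $V$ with values in $H(\xi)_{(r,\ldots,r)}$, so it belongs to $\G(V)$. The coordinates $t_j(\xi) + T_j$ of this point are algebraically independent over $K$. The point therefore lies over a generic point of $V_K$, and $h(\xi,r) \in \G(U)$. Thus $h(f(-),r)$ is the required deformation.
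\end{proof}

\begin{proof}[Proof of Theorem \ref{thmintro:realization}]
Extend $\G$ by colimits to presheaves of spaces on $\Sm_F$. By Lemma \ref{lem:aone} and Proposition \ref{prop:birational}, it inverts the projections $V \times \aone \to V$ and the dense open immersions. It sends the empty scheme to the empty space. It remains to see that elementary distinguished squares go to homotopy pushouts, and we argue as for birational presheaves in \cite{AH}.

Consider the square defined by an open immersion $U \to V$ and an \'etale map $W \to V$. We may assume $V$ is connected. If $U$ is empty, then $W \to V$ is an isomorphism. Otherwise $U \to V$ and $U \times_V W \to W$ are both dense open immersions. In either case $\G$ takes two parallel sides of the square to weak equivalences.
\end{proof}

\begin{cor}
\label{cor:obstruction}
Let $V$ be a smooth $F$-variety. If $V$ is retract rational, or if $V$ is proper and $\aone$-connected, then $\G(V)$ is weakly contractible.
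\end{cor}

\begin{proof}
In the first case, a dense open subset of $V$ is a retract of a dense open subset of affine space. In the second case, the generic point of $V$ is $R$-equivalent to an $F$-point \cite{AM}. Hence the inclusion of some dense open $U \subset V$ is joined to a constant map by a chain of morphisms $U \times \aone \to V$. The weak equivalence $\G(U) \to \G(V)$ is then null-homotopic.
\end{proof}

\subsection{Confining the Gauss locus}
We next construct fibrations that have no effect on $0$-cycles, but that force given functions on the base to be bounded on the Gauss locus.

Let $B$ be a smooth affine $k$-variety. For $\ell = 2,3$, let $B_{\ell} \to B$ be a connected finite \'etale cover of degree $\ell$. View ${\mathcal O}(B_{\ell})$ as a vector bundle $E_{\ell}$ on $B$, with norm $N_{\ell}: E_{\ell} \to \aone$, and let $\Tr: E_2 \to \aone$ be the trace. Fix a unit $u$ and non-zero functions $f_1,\ldots,f_m$ on $B$.

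Use fibre coordinates $(y_j,z_j)_{1 \leq j \leq m}$ on the bundle $(E_2 \oplus E_3)^{\oplus m}$, and put $c_j = f_j \cdot (1-uN_3(z_j))$. Let $X^{\circ}$ be the locally closed subscheme of this bundle defined by
\begin{equation}
\label{eqn:main}
f_j \cdot (1-uN_2(y_j))(1-uN_3(z_j)) = \Tr(y_j), \qquad N_2(1+uc_jy_j) \neq 0 \qquad (1 \leq j \leq m).
\end{equation}
It contains the zero section over the closed subscheme $\{f_1 = \cdots = f_m = 0\}$ of $B$.

\begin{lem}
\label{lem:rational}
The scheme $X^{\circ}$ is smooth and integral. For $\ell = 2,3$, the scheme $X^{\circ} \times_B B_{\ell}$ is birational over $B_{\ell}$ to $B_{\ell} \times \aff^{4m}$.
\end{lem}

\begin{proof}
Over $B_2$ we may write $y_j = (y_j',y_j'')$, with norm $y_j'y_j''$ and trace $y_j'+y_j''$. The $j$-th equation becomes
\[
y_j'(1+uc_jy_j'') = c_j - y_j'',
\]
and $1+uc_jy_j''$ is invertible by the second condition in \eqref{eqn:main}. So the coordinates $(y_j'',z_j)$ identify $X^{\circ} \times_B B_2$ with an open subscheme of $B_2 \times \aff^{4m}$. On this open subscheme,
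\[
1+uc_jy_j' = \frac{1+uc_j^2}{1+uc_jy_j''}, \qquad 1-uN_2(y_j) = \frac{1+u(y_j'')^2}{1+uc_jy_j''}.
\]
The subscheme is thus defined by the non-vanishing of the non-zero polynomials $1+uc_jy_j''$ and $1+uc_j^2$, so it is non-empty. It follows that $X^{\circ}$ is smooth and integral. We also see that the functions $f_j$, $1-uN_2(y_j)$ and $N_3(z_j)$ are invertible on a dense open subset $X' \subset X^{\circ}$.

Over $B_3$ the cubic algebra splits off a factor of rank $1$. We may write $z_j = (z_j',z_j'')$ and $N_3(z_j) = z_j'N(z_j'')$, where $N$ is the norm of the factor of rank $2$. On $X' \times_B B_3$ the $j$-th equation can be solved uniquely for $z_j'$. Hence the coordinates $(y_j,z_j'')$ identify $X' \times_B B_3$ with an open subscheme of $B_3 \times \aff^{4m}$.
\end{proof}

Now let $P$ be a simplicial complex with vertex set $\{0,\ldots,d\}$, and put
\[
\Delta = \Spec k[x_0,\ldots,x_d]/(x_0+\cdots+x_d-1).
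\]
For a non-empty face $\sigma$ of $P$, let $\Delta^{\sigma} \subset \Delta$ be the affine subspace on which $x_i = 0$ for all $i \notin \sigma$. By a {\em non-face} we mean a non-empty set $S$ of vertices that is not a face of $P$. The monomial $x_S = \prod_{i \in S}x_i$ of a non-face is non-zero on $\Delta$ and vanishes on every $\Delta^{\sigma}$. We apply the construction above to the following data.

\medskip
\noindent{\em Setting (i).} Here $F = k$, and its completion $K$ is a $p$-adic field. Choose a uniformizer $u \in k$. Choose extensions $L_2$ and $L_3$ of $k$, of degrees $2$ and $3$, such that each $L_{\ell} \otimes_k K$ is an unramified field extension of $K$; they are obtained by lifting irreducible polynomials over $\widetilde{K}$. Take $B = \Delta$ and $B_{\ell} = \Delta \otimes_k L_{\ell}$. The functions $f_j$ are the $x_S/u$, where $S$ runs through the non-faces. The zero section gives compatible embeddings $\Delta^{\sigma} \to X^{\circ}$.

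\medskip
\noindent{\em Setting (ii).} Take $B = \Spec \cplx[u^{\pm 1},v^{\pm 1},a,b] \times \Delta$, and let $B_{\ell}$ be the cover obtained by adjoining an $\ell$-th root of $v$. The functions $f_j$ are
\[
(a^2-u^3+1)/5, \qquad (b^2-v^3+1)/5, \qquad x_S/5 \quad (S \text{ a non-face}).
\]
Let $J$ be the elliptic curve $a^2 = u^3-1$, and let $F = \cplx(J \times J)$. Write $(u_0,v_0,a_0,b_0) \in F^4$ for the coordinates of the generic point of $J \times J$. The zero section over $\{(u_0,v_0,a_0,b_0)\} \times \Delta^{\sigma}_F$ gives compatible embeddings $\Delta^{\sigma}_F \to X^{\circ}_F$.

Extend the $5$-adic absolute value to $\cplx$, and let $\kappa$ be its algebraically closed residue field. Give $F$ the absolute value that extends the Gauss norm of radii $(1,1)$ on $\cplx(u_0,v_0)$. The curve $J$ has good reduction $\widetilde{J}$, and $\widetilde{K} = \kappa(\widetilde{J} \times \widetilde{J})$.

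\medskip
The first setting requires the following inequality.

\begin{lem}
\label{lem:norm}
Let $K$ be a $p$-adic field with uniformizer $u$, and let $L/K$ be an unramified extension of degree $\ell > 1$. For every tuple $r$ and every $y \in L \otimes_K K_r = L_r$,
\[
|1-uN(y)| = \max(1,|u||y|^{\ell}),
\]
where $N$ is the norm from $L_r$ to $K_r$.
\end{lem}

\begin{proof}
By continuity we may assume that $y = g/h$, with non-zero $g \in L[T]$ and $h \in K[T]$. Since $|N(g)| = |g|^{\ell}$, the formula can fail only if
\[
|h^{\ell}-uN(g)| < |h|^{\ell} = |u||g|^{\ell}.
\]
For a non-zero polynomial $e = \sum e_{\nu}T^{\nu}$, let $\nu(e)$ be the lexicographically largest exponent with $|e_{\nu}|r^{\nu} = |e|$. As in the proof of Gauss's lemma, $\nu(ee') = \nu(e) + \nu(e')$. Moreover, $\nu(e)$ is unchanged by Galois conjugation, and by adding a polynomial of smaller norm. The displayed inequality therefore gives $\nu(h) = \nu(g)$. It follows that $|h|/|g|$ lies in $|L^{\times}| = |u|^{\Z}$. But $|h|/|g| = |u|^{1/\ell}$, a contradiction.
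\end{proof}

\begin{prop}
\label{prop:confined}
In both settings there are a real number $0 < \theta < 1$ and an open and closed subset $\Omega \subset \G(X^{\circ}_F)$ with the following properties. The set $\Omega$ contains every $\G(\Delta^{\sigma}_F)$, and $|x_S| \leq \theta$ on $\Omega$ for every non-face $S$.
\end{prop}

\begin{proof}
In setting (i), take $\Omega = \G(X^{\circ})$. Each point of $\Omega$ comes from a point of $X^{\circ}$ with values in some $K_r$. Apply Lemma \ref{lem:norm} to the equation \eqref{eqn:main} attached to $S$. Since $|\Tr(y)| \leq |y|$, we get
\[
|x_S/u| \leq \frac{|y|}{\max(1,|u||y|^2)} \leq |u|^{-1/2}.
\]
So we may take $\theta = |u|^{1/2}$.

In setting (ii), let $\Omega$ be the open subset on which
\[
|u-u_0|,\ |v-v_0|,\ |a-a_0|,\ |b-b_0| < 1.
\]
It contains every $\G(\Delta^{\sigma}_F)$. Use the basis $1,v^{1/\ell},\ldots,v^{(\ell-1)/\ell}$ of $E_{\ell}$, and let $\|y\|$ denote the largest absolute value of a coordinate of $y$. The form $Q_{\ell}(e,y) = e^{\ell}-uN_{\ell}(y)$ in $\ell+1$ variables has coefficients in $\Z[u,v]$. At every point of $\Omega$ its reduction is one and the same form $\widetilde{Q}_{\ell}$, defined over $\widetilde{K}$.

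The form $\widetilde{Q}_{\ell}$ is anisotropic over $\widetilde{K}$. Indeed, $\widetilde{K}$ embeds into $\kappa((v))((u))$, and over that field $N_{\ell}$ takes each non-zero vector to a non-zero element whose $u$-adic valuation is divisible by $\ell$. For any $\xi \in \G(X^{\circ}_F)$, the residue field of $H(\xi)$ lies in a purely transcendental extension of $\widetilde{K}$, so $\widetilde{Q}_{\ell}$ stays anisotropic over it. Hence
\[
|1-uN_{\ell}(y)| = \max(1,\|y\|)^{\ell} \qquad \text{for } \xi \in \Omega \text{ and } y \in H(\xi)^{\ell}.
\]
Since $|\Tr(y)| \leq \|y\|$, the equations \eqref{eqn:main} give $|f_j| \leq 1$ on $\Omega$. We may therefore take $\theta = |5|$.

It remains to show that $\Omega$ is closed. Let $\xi \in \G(X^{\circ}_F)$ lie in its closure. By continuity, the functions $u,v,a,b$ and all the $f_j$ have absolute value at most $1$ at $\xi$. The bounds on the first two $f_j$ show that the reduction of $(u,v,a,b)$ at $\xi$ is a point of $\widetilde{J} \times \widetilde{J}$. This point has values in a purely transcendental extension of $\widetilde{K}$. Every rational map from affine space to an elliptic curve is constant, so the point is defined over $\widetilde{K}$.

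Lift it to $(u_1,v_1,a_1,b_1) \in K^4$. The inequalities $|u-u_1|, |v-v_1|, |a-a_1|, |b-b_1| < 1$ define an open neighborhood of $\xi$, which must meet $\Omega$. By the ultrametric inequality this neighborhood equals $\Omega$. Thus $\xi \in \Omega$.
\end{proof}

\subsection{The retraction and the main result}

\begin{lem}
\label{lem:retraction}
In both settings there is a continuous map $\rho: \G(X^{\circ}_F) \to |P|$ that sends each $\G(\Delta^{\sigma}_F)$ into the closed simplex $|\sigma|$.
\end{lem}

\begin{proof}
Take $\Omega$ and $\theta$ as in Proposition \ref{prop:confined}. For $\xi \in \Omega$, put
\[
\lambda_i(\xi) = \max\big(|x_i(\xi)|-\theta^{1/(d+1)},\,0\big).
\]
Since $\sum x_i = 1$, some $|x_i(\xi)|$ is at least $1$. So the set $S = \{i : \lambda_i(\xi) > 0\}$ is non-empty. It is a face of $P$, because $|x_S(\xi)| > \theta^{|S|/(d+1)} \geq \theta$. Let $\rho(\xi)$ be the point of $|P|$ with barycentric coordinates proportional to the $\lambda_i(\xi)$. On $\G(\Delta^{\sigma}_F)$ we have $\lambda_i = 0$ for $i \notin \sigma$, as required. Since $\Omega$ is open and closed, we may extend $\rho$ by a constant on its complement.
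\end{proof}

\begin{proof}[Proof of Theorem \ref{thmintro:main}]
Let $X$ be a smooth projective compactification of $X^{\circ}$. By Lemma \ref{lem:rational}, in setting (i) the variety $X$ becomes rational over $L_2$ and over $L_3$. In setting (ii) the varieties $B_2$ and $B_3$ are rational, so $X$ has unirational parametrizations of degrees $2$ and $3$. In both settings $X$ has a $0$-cycle of degree $1$. By pull-back and push-forward, the group of classes of $0$-cycles of degree $0$ over any extension of $k$ is killed by $2$ and by $3$. So $X$ is universally $CH_0$-trivial.

Each $\Delta^{\sigma}_F$ is contractible in $\ho{F}$. Hence the homotopy colimit of these schemes, over the poset of non-empty faces of $P$, is the constant motivic space $|P|$. The embeddings $\Delta^{\sigma}_F \to X^{\circ}_F$ thus define a morphism $\alpha: |P| \to X^{\circ}_F$ in $\ho{F}$, which is the same as a map of spaces $|P| \to \Map_{\ho{F}}(\Spec F, X^{\circ}_F)$. The inclusion $X^{\circ}_F \to X_F$ is an equivalence in $\hob{F}$. By Theorem \ref{thmintro:realization} and Lemma \ref{lem:retraction}, we obtain maps
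\[
|P| \longrightarrow \M_F(X) \longrightarrow \R_F(X) \simeq \Map_{\hob{F}}(\Spec F, X^{\circ}_F) \stackrel{\G}{\longrightarrow} \G(X^{\circ}_F) \stackrel{\rho}{\longrightarrow} |P|.
\]
Because $\G$ preserves colimits and the final object, the composite is $\rho \circ \G(\alpha)$. By Lemma \ref{lem:retraction}, it factors as
\[
|P| \simeq \hocolim_{\sigma} \G(\Delta^{\sigma}_F) \longrightarrow \hocolim_{\sigma} |\sigma| \longrightarrow |P|.
\]
The first arrow is an equivalence, since the spaces $\G(\Delta^{\sigma}_F)$ and $|\sigma|$ are all contractible. The second is the usual equivalence between a simplicial complex and the homotopy colimit of its simplices. The composite is therefore a homotopy equivalence, and we compose the last map with its inverse.
\end{proof}

\begin{cor}
\label{cor:dimension}
Let $X$ be the variety constructed above, in either setting. If $H^i(P,A) \neq 0$ for some abelian group $A$, then $X$ is not stably birational to any $k$-variety of dimension less than $i$.
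\end{cor}

\begin{proof}
Let $Y$ be a smooth affine variety such that $Y \times \aff^s$ and $X^{\circ} \times \aff^{s'}$ have a common dense open subset $U$. Since $k$ is infinite, $Y' = U \cap (Y \times \{c\})$ is non-empty for some $c \in \aff^s(k)$. The map $Y' \to U$ is an equivalence in $\hob{k}$, and so is its composite $g$ with the projection to $X^{\circ}$.

By Theorem \ref{thmintro:realization}, the map $\G(g): \G(Y'_F) \to \G(X^{\circ}_F)$ is a weak equivalence. Hence $\rho \circ \G(g)$ has a section $|P| \to \G(Y'_F)$ up to homotopy. Let $C$ be the image of this section. Then $H^i(P,A)$ is a direct summand of the \v{C}ech cohomology group $\check{H}^i(C,A)$. But $C$ is a compact subset of the Berkovich space of $Y_F$, whose covering dimension is at most $\dim Y$ \cite[Proposition 1.2.18]{BerkovichEtale}. So $i \leq \dim Y$.
\end{proof}

\begin{ex}
\label{ex:sphere}
Take $k = \Q$ and $u = p = 2$. Let $L_2 = \Q(\zeta_3)$ and $L_3 = \Q(\zeta_7+\zeta_7^{-1})$; the prime $2$ is inert in both fields. If $P$ is the boundary of the $(i+1)$-simplex, there is only one non-face. Then $X$ is birational to the affine variety
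\[
x_0 \cdots x_{i+1}\,(1-2N_2(y))(1-2N_3(z)) = 2\Tr(y), \qquad x_0+\cdots+x_{i+1} = 1,
\]
of dimension $i+5$. It is rational over $L_2$ and over $L_3$, and the sphere $S^i$ is a retract of $\R_{\Q}(X)$. By Corollary \ref{cor:dimension}, it is not stably birational over $\Q$ to any variety of dimension less than $i$. Setting (ii) gives a universally $CH_0$-trivial unirational complex variety of dimension $i+17$ for which the same bound holds over $\cplx$.
\end{ex}

\begin{rem}
\label{rem:stable}
Since $\G$ preserves colimits, it induces a functor on $S^1$-spectra that sends $\Sigma^{\infty}_s V_+$ to $\Sigma^{\infty}\G(V)_+$ and inverts dense open immersions. Apply this functor to $\Sigma^{\infty}_s\alpha_+$ and compose with $\rho$. It follows that the stable homotopy group $\pi_i^s(|P|_+)$ is a direct summand of $\bpi_i^s(X_{F+})(F)$ for every $i$, and that it remains a summand after birational localization. In the same way, $H_i(P,\Q)$ is a direct summand of the rational $\aone$-homology group ${\mathbf H}_i^{\aone}(X_F,\Q)(F)$, before and after birational localization. By contrast, the birational Chow motive of $X$ is trivial even with integral coefficients.
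\end{rem}

\end{document}
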